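\documentclass[12pt, oneside]{amsart}
\usepackage{geometry}
\usepackage{amsmath, amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\h}{\mathbf{h}}
\newcommand{\I}{\mathbf{I}}
\newcommand{\ii}{\mathbf{i}}
\newcommand{\eps}{\varepsilon}

\title{Sticky Furstenberg sets and a sharp sum-product theorem in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
After solving a discrete model of the problem, Zhang conjectured that a $\beta$-Furstenberg set in $\R^n$ has Hausdorff dimension at least $\frac{n-1}{2}+\frac{n+1}{2}\beta$. We prove this in every dimension for sticky sets when $\beta\le 1/n$, and we prove it up to an error $O(\beta^2 n)$ for larger $\beta$. No regularity is assumed of the subsets marked on the lines, and the exponent is attained by sticky $\delta$-discretized examples. The main tool is a sum-product theorem for scalars acting on $\R^d$ which gains $\beta$ in each of the $d$ dimensions. We deduce it from the one-dimensional theorem of Orponen and Shmerkin.
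\end{abstract}

\section{Introduction}

\subsection{The Furstenberg set problem and its discrete model}

Let $0<\beta\le 1$. A set $K\subseteq\R^n$ is a \emph{$\beta$-Furstenberg set} if there is a family $L$ of lines, containing a line in every direction, such that $\dim_H(K\cap l)\ge\beta$ for all $l\in L$. Put
\[
\gamma_n(\beta)=\frac{n-1}{2}+\frac{n+1}{2}\beta .
\]
Zhang \cite{Zhang} proved that a finite set with $N^\beta$ points on a line in each direction of a $\frac1N$-net has $\gtrsim N^{\gamma_n(\beta)}$ points, and that this is best possible. Here $A\gtrsim B$ means $A\ge cB$ with $c>0$ depending only on fixed parameters. His proof uses exact incidences and does not apply to tubes. It led him to the following conjecture, which extends Wolff's planar one \cite{Wolff}.

\begin{conj}[\cite{Zhang}]\label{conj}
Every $\beta$-Furstenberg set in $\R^n$ has Hausdorff dimension at least $\gamma_n(\beta)$.
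\end{conj}

In the plane, Orponen and Shmerkin \cite{OS} treated regular families of lines, and Ren and Wang \cite{RW} then proved the conjecture in full. The case $\beta=1$ is a form of the Kakeya conjecture. That conjecture was proved in $\R^3$ by Wang and Zahl \cite{WZ,WZ2} and in $\R^4$ in \cite{OpenAI}, and \cite{Kulkarni} reports that a recent manuscript on local smoothing settles all dimensions.

These advances do not give Conjecture \ref{conj} when $n\ge3$ and $0<\beta<1$. The Kakeya maximal estimate yields only $n\beta$, and the fact that two points determine a line yields $\frac{n-1}{2}+\beta$. The difficulty is to gain $\beta/2$ in each of the $n-1$ directions transverse to the lines. The sharp higher-dimensional results we found in the literature address different questions. For instance, \cite{Nie} concerns hyperplanes, and \cite{OS2,CSWZ} impose a local non-concentration condition which excludes the arithmetic examples responsible for $\gamma_n(\beta)$.

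\subsection{Main results}

Following \cite{WZ}, we call a Furstenberg set \emph{sticky} if $L$ can be chosen with packing dimension $n-1$, the smallest possible value. For the planar Furstenberg problem, and for the Kakeya problem in $\R^3$, the sticky case came first and was a key input to the general one. Define
\[
e_n(\beta)=0\quad(0<\beta\le\tfrac1n),\qquad e_n(\beta)=\tfrac43(n-1)\beta^2\quad(\tfrac1n<\beta\le\tfrac12).
\]

\begin{thm}[Main theorem]\label{main}
Let $n\ge2$ and $0<\beta\le\frac12$. Every sticky $\beta$-Furstenberg set in $\R^n$ has Hausdorff dimension at least $\gamma_n(\beta)-e_n(\beta)$. In particular, Conjecture \ref{conj} holds for sticky sets when $\beta\le 1/n$.
\end{thm}

We deduce this from a statement at a single scale. Write $d=n-1$, and identify $(X,Y)\in\R^{2d}$ with the line $\{(X+tY,t):t\in\R\}$. We call $Y$ its direction.

\begin{thm}[Discretized version]\label{discrete}
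Let $0<\beta\le\frac12$ and $\eps>0$. There is $\eta>0$ such that the following holds for all small $\delta=2^{-N}$. Let $L\subseteq[-1,1]^{2d}$ be finite and nonempty, and let $E\subseteq\R^n$ be a union of dyadic $\delta$-cubes. Assume that, for every dyadic $\rho\in[\delta,1]$:
\begin{enumerate}
\item[(a)] $L$ meets at most $\delta^{-\eta}\rho^{-d}$ dyadic $\rho$-cubes;
\item[(b)] each dyadic $\rho$-cube of $\R^d$ contains the directions of at most $\delta^{-\eta}\rho^d|L|$ lines of $L$;
\item[(c)] for each $(X,Y)\in L$, the set $\{t\in[0,1]:(X+tY,t)\in E\}$ carries a probability measure, independent of $\rho$, giving mass at most $\delta^{-\eta}\rho^\beta$ to each interval of length $\rho$.
\end{enumerate}
Then $E$ consists of at least $\delta^{-\gamma_n(\beta)+e_n(\beta)+\eps}$ cubes.
\end{thm}

Section \ref{sec:example} shows that $\gamma_n(\beta)$ cannot be increased here. So Theorem \ref{discrete} is sharp for $\beta\le1/n$, and sharp to first order in $\beta$ uniformly in $n$. We do not prove the whole of Conjecture \ref{conj}: stickiness is essential to our argument, and for $\beta>1/n$ we do not obtain the exact exponent.

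\subsection{Ingredients: a sum-product theorem in $\R^d$}

Choose a random line and a random marked point on it, and let $m$ be the normalized entropy of the line given the point. The set has dimension at least $d+\beta-m$, so we want $m\le(1-\beta)d/2$. Stickiness lets us pass to an extremal example that looks the same at all scales. There the directions through a point form a set $B\subseteq\R^d$ of dimension $m$, and a small piece of a horizontal slice is a set $A\subseteq\R^d$ of dimension $d-m$. Moving to a nearby marked time shows that $A+uB$ is no larger than $A$ for a $\beta$-dimensional set of scalars $u$. This outline is taken from \cite{OS,OS2,WZ}, and we carry it out with local entropy averages in the spirit of \cite{HS}.

It remains to prove $\dim A\ge\dim B+\beta d$. For $d=1$ this is the $ABC$ theorem of \cite{OS}. For $d>1$, projection theorems such as \cite{He} give a small unspecified gain. Slicing along a generic flag also fails, because each one-dimensional piece of $B$ may be a point or an interval, and then the $ABC$ theorem gains nothing.

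Theorem \ref{sumproduct} gives the full gain, provided that $B$ has dimension at most $(1-\beta)i$ in each $i$-dimensional subspace and $A$ has dimension at least $\beta i$ in each $i$-dimensional quotient. Its proof constructs a good flag. A difference of two points of $B$ gives a line along which $A$ is large. A large Fourier coefficient of $A$ gives a hyperplane modulo which $B$ is small. A variational argument, reminiscent of the critical subspaces of \cite{BCCT}, turns these two facts into a splitting of $\R^d$.

The two hypotheses on subspaces are checked in Lemma \ref{subspaces}, by comparing $n$ marked times on the same line. This is the source of the restriction $\beta\le1/n$. The only deep result we quote is Theorem \ref{ABC}, and no Kakeya estimate is used.

\section{Entropy conventions and the sum-product theorem}

\subsection{Entropy in the limit}

We argue by compactness. Each object below is a sequence of systems of finitely valued random variables, and each term comes with an integer $N$. We suppress the index and put $\delta=2^{-N}$. All limits are taken along a fixed nonprincipal ultrafilter, along which $N\to\infty$. Probability spaces may be enlarged freely.

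For a bounded random vector $x$ and $0\le b\le1$, let $x_b$ be the dyadic cube of side $2^{-\lfloor bN\rfloor}$ containing $x$. Inside an entropy, a vector $x$ stands for $x_1$, while other variables are read exactly. With Shannon entropy $H$ and mutual information $I$ in bits, put
\[
\h(x|C)=\lim\frac{H(x|C)}N,\quad \I(x;V|C)=\lim\frac{I(x;V|C)}N,\quad \ii(x|C)=-\frac{\log_2\Prob(x|C)}N .
\]
Thus $\ii$ is a random variable whose mean tends to $\h$. We say that $V$ \emph{determines} $x$ if $\h(x|V)=0$. For a subspace $U$, we write $x/U$ for the orthogonal projection of $x$ to $U^\perp$. An \emph{event} always has probability bounded away from $0$. We use the following elementary facts.
\begin{enumerate}
\item[(E1)] In probability, $\ii(x|C,V)\le\ii(x|C)+o(1)$, with equality if $\I(x;V|C)=0$. This follows from Markov's inequality for $\Prob(x|C)/\Prob(x|C,V)$.
\item[(E2)] Conditioning on an event changes $\ii$ by $o(1)$ in probability. Each value of $\h$ is the weighted average of its values on an event and on the complement.
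\end{enumerate}
A scalar $u$ is \emph{$\beta$-Frostman over $C$} if $\ii(u_b|C)\ge\beta b-o(1)$ in probability for every $b$.

\subsection{Windows, classes and zooming}

Our objects consist of a variable $C$, called the \emph{base}, a vector $x$, and a scalar. For $0\le b<c\le1$, the \emph{window} $[b,c]$ is obtained as follows. Adjoin $x_b$ to the base, replace $x$ by the fractional part of $2^{\lfloor bN\rfloor}x$, and replace $N$ by $\lfloor cN\rfloor-\lfloor bN\rfloor$. The scalar is not rescaled.

A \emph{class} is a nonempty collection of objects with two properties. It is closed under passing to windows and conditioning on events. It is also defined by countably many conditions, each saying that a number computed from the individual terms has limit at most $0$. Conditions involving every $b$ reduce to rational $b$.

Given a sequence of members, choose from the $j$-th one a term with $N\ge j$ at which the first $j$ conditions hold up to $1/j$. These terms form a member, called a \emph{diagonal limit}. Countably many other limiting quantities can be controlled at the same time. In particular, suprema of entropies over a class are attained.

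Call a functional \emph{subadditive} if it averages as in (E2) and is at most the length-weighted average of its values on the windows of any partition of $[0,1]$. \emph{The maximizers of a subadditive functional again form a class.}

Finally, let $\omega$ be a random point of a fixed compact manifold, correlated with $x$ in any way. Cut an interval of scales into $M$ equal windows, and round $\omega$ to their precision, obtaining $\omega'$ with $\h(\omega'|C)=O(1/M)$. By the chain rule, the mutual information between $\omega'$ and the vector of a window, given its base and in its own normalization, is $O(1/M)$ on average. So if bounded numbers $\Phi_j$ are attached to the windows, some window has mutual information $O(M^{-1/2})$ and has $\Phi_j$ at least the average minus $O(M^{-1/2})$. A diagonal limit as $M\to\infty$ gives a member with
\[
\I(\omega';x|C)=0,
\]
in which $\Phi$ is at least the limit inferior of the averages. We call this \emph{zooming}.

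\subsection{The sum-product theorem}

A \emph{triple} $(C;y,z,u)$ consists of a base, bounded vectors $y,z\in\R^d$, and a scalar $u\in[-1,1]$ which is $\beta$-Frostman over $C$, such that
\begin{equation}\label{triple}
\h(y,z,u|C)=\h(y|C)+\h(z|C)+\h(u|C),\qquad \h(z+uy|u,C)\le\h(z|C).
\end{equation}
In a window, both $y$ and $z$ are rescaled. For a random subspace $U\subseteq\R^d$ of fixed dimension, correlated with the triple in any way, put
\[
k(U)=\h(y\,|\,y/U,U,C),\qquad p(U)=\h(z\,|\,z/U,U,C).
\]
These are the dimensions of the fibres of $y$ and $z$ along $U$.

\begin{thm}[Sum-product in $\R^d$]\label{sumproduct}
Let $0<\beta<1$. Suppose that a triple satisfies $k(U)\le\kappa_i$ and $p(U)\le\sigma_i$ for every random subspace $U$ of dimension $i$, for $0\le i\le d$. Suppose that this remains true in every window and after conditioning on any event. Then
\[
\h(y|C)\le\max_i\big(\kappa_i-(1-\beta)i\big)+\max_i\big(\sigma_i-\beta i\big).
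\]
\end{thm}

For example, $\kappa_i=(1-\beta)i$ and $\sigma_i=\h(z|C)-\beta(d-i)$ give $\h(z|C)\ge\h(y|C)+\beta d$. We prove Theorem \ref{sumproduct} in Section \ref{sec:sp}.

\section{Proof of Theorem \ref{main} and Theorem \ref{discrete}}

A \emph{configuration} $(C,\ell,t)$ consists of a base, a line $\ell=(X,Y)\in[-1,1]^{2d}$ and a time $t\in[0,1]$, such that $t$ is $\beta$-Frostman over $(C,\ell_1)$ and
\[
\h(\ell_b|C)=\h(Y_b|C)=db\qquad(0\le b\le1).
\]
Thus $Y_b$ and $C$ determine $\ell_b$. We may round $\ell$ and $t$ to precision $\delta$. By (E1) and (E2), configurations form a class, with $\ell$ as the rescaled vector. Put $Z=X+tY$, and let $m$ be the maximum of $\h(\ell|Z,t,C)$ over this class.

\begin{prop}\label{mult}
For $0<\beta\le\frac12$ we have $m\le\frac12(1-\beta)d+e_n(\beta)$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{discrete}, assuming Proposition \ref{mult}]
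Otherwise there is a sequence of counterexamples with $\eta\to0$ and $N\to\infty$. Choose $\ell$ uniformly in $L$, choose $t$ according to (c), and round both. By (a), (b) and (c), this is a configuration with trivial base. The point $(Z,t)$ is within $O(\delta)$ of $E$. So the normalized logarithm of the number of cubes of $E$ has limit at least
\[
\h(Z,t)=\h(\ell)+\h(t|\ell)-\h(\ell|Z,t)\ge d+\beta-m\ge\gamma_n(\beta)-e_n(\beta),
\]
a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Fix $\beta'<\beta$, $\eps>0$ and $v>\dim_HK$. Take $\eta$ from Theorem \ref{discrete} for $\beta'$. Split $L$ into countably many parts and make an affine change of coordinates. We may then assume that $L\subseteq[-1,1]^{2d}$ has upper box dimension less than $d+\eta/2$, and that its directions have positive outer measure. We may also assume that each set $\{t\in[0,1]:(X+tY,t)\in K\}$, for $(X,Y)\in L$, has $\beta'$-dimensional Hausdorff content $\gtrsim1$.

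Cover $K$ by arbitrarily small dyadic cubes with $\sum(\text{side})^v\le1$, and let $E_N$ be the union of those of side $2^{-N}$. By subadditivity, there is a large $N$ for which the lines meeting $E_N$ in a set of times of content $\gtrsim N^{-2}$ have a direction set of outer measure $\gtrsim N^{-2}$. Keep one such line for each $2^{-N}$-cube of directions that occurs. Then (a) and (b) hold, and (c) holds by Frostman's lemma. As $E_N$ has at most $2^{vN}$ cubes, $v\ge\gamma_n(\beta')-e_n(\beta')-\eps$. Finally $e_n(\beta')\le e_n(\beta)$, so we may let $\beta'\to\beta$ and $\eps\to0$.
\end{proof}

\subsection{Extremal configurations}

The functional $\h(\ell|Z,t,C)$ is subadditive by the chain rule, so its maximizers form a class. Zooming with $\omega=t$ gives a maximizer with $\I(\ell;t|C)=0$. We call such configurations \emph{extremal}. They form a class as well.

In an extremal configuration, the finer digits of $t$ carry no information about $\ell$. Extremality of the windows therefore gives $\h(\ell_c|\ell_b,Z_c,t,C)=m(c-b)$ and $\h(\ell_c|Z_c,t,C)=mc$. Hence, for $b\le c$,
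\begin{equation}\label{ext}
\h(\ell_b|Z_c,t,C)=mb,\quad \h(Z_c|t,C)=(d-m)c,\quad \I(Z_c;\ell_b|Z_b,t,C)=0 .
\end{equation}

\subsection{Subspaces}

Let $J=\lfloor2/\beta\rfloor-1$, and put
\[
\theta_i=\max\Big\{\frac in,\ \frac{2(Ji-d)}{J(J+1)}\Big\}.
\]
We have $\frac2{J+1}\ge\beta$. Since $\beta\le\frac12$, we also have $J\ge\frac1\beta$ and $J+1\ge\frac3{2\beta}$. Therefore
\begin{equation}\label{theta}
\beta i-\theta_i\le e_n(\beta)\qquad(0\le i\le d).
\end{equation}
The next lemma says that the directions through a point cannot nearly fill a subspace, and that no quotient of a slice is very small.

\begin{lem}\label{subspaces}
In an extremal configuration, for $b<c$ and any random subspace $U\subseteq\R^d$ of dimension $i$,
\begin{enumerate}
\item[(i)] $\h(\ell_c\,|\,\ell_b,Z_c,(Y/U)_c,U,t,C)\le(c-b)(i-\theta_i)$;
\item[(ii)] $\h(Z_c\,|\,Z_b,(Z/U)_c,U,t,C)\le(c-b)(d-m-\theta_{d-i})$.
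\end{enumerate}
\end{lem}

\begin{proof}
Put $s=i$ in case (i) and $s=d-i$ in case (ii). The case $s=0$ is immediate, so let $s\ge1$.

\emph{Step 1: making $U$ independent of the line.} Cut $[b,c]$ into $M$ equal windows. By the chain rule, the left side divided by $c-b$ is at most the average over these windows of
\[
\Phi=\h(\ell|Z,Y/U,U,t,C)\ \text{ in case (i)},\qquad \Phi=\h(Z|Z/U,U,t,C)\ \text{ in case (ii)},
\]
where $U$ is rounded to the precision of the window. In case (ii) we must justify adjoining $\ell_{b'}$ to the base of the window starting at $b'$. Only the joint law of $U$ with $(C,t,Z_c)$ matters, so we may take $U$ conditionally independent of $\ell$ given these. Then (\ref{ext}) gives $\I(\ell_{b'};Z_c,U|Z_{b'},t,C)=0$, as required.

Take $\max(n,J)$ copies $(t_j,U_j)$ of $(t,U)$, conditionally independent given $(C,\ell)$. Let $T_j=U_j$ in case (i) and $T_j=U_j^\perp$ in case (ii). Zoom with $\omega$ equal to the whole list of copies. By the Frostman condition, $|t_j-t_l|\ge\delta^{o(1)}$ for $j\ne l$ with probability $1-o(1)$, and this persists in the zoom.

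We choose the values of $M$ as follows. For each $j$, consider the singular values of the matrix formed from orthonormal bases of $T_1,\dots,T_j$. Let $\delta'$ be the precision of the window $[b,c]$. The intervals $[\delta'^{\,1/M},\delta'^{\,1/M^2})$ are disjoint for $M=2^{2^q}$, $q=1,2,\dots$. So the probability that some singular value lies in such an interval tends to $0$ as $q\to\infty$. We use these $M$. After zooming, with probability $1-o(1)$, every singular value is either $O(\delta)$ or at least $\delta^{o(1)}$.

Let $D$ be the new base together with the rounded list. Then $\I(\ell;D|C)=0$. Consequently
\[
\h(X|Y,D)=0,\qquad\h(Y|D)=d,\qquad\h(X+t_jY|D)=d-m,
\]
and conditioning on $D$ does not change $\Phi$. By symmetry, $\Phi$ is the same for all copies. Put $\theta=s-\Phi$ in case (i). In case (ii) put $\theta=d-m-\Phi=\h((X+t_jY)/U_j|D)$. We must show $\theta\ge\theta_s$.

\emph{Step 2: linear algebra.} For a symmetric convex body $\Lambda\subseteq\R^q$, let $|\Lambda|=N^{-1}\log_2(\operatorname{vol}\Lambda/\delta^q)$. We ignore errors $o(1)$. By John's theorem, $|\Lambda+\Lambda'|+|\Lambda\cap\Lambda'|=|\Lambda|+|\Lambda'|$. Also $|\Lambda|=|\Lambda\cap\ker\pi|+|\pi\Lambda|$ when $\pi(X,Y)$ is $Y$ or $X+t_jY$.

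Let $\Lambda_j$ be the $\delta$-neighborhood of $\{(-t_jy,y):y\in T_j,\ |y|\le1\}$, and let $\Sigma_j=\Lambda_1+\dots+\Lambda_j$. Let $v_j$ be the size of the projection of $\Sigma_j$ to the $Y$ coordinate, with $v_0=0$. Let $\Gamma_j=\Sigma_j\cap\{Y=0\}$, viewed in $\R^d$.

Since the times are separated, the image of $\Sigma_j$ under $X+t_jY$ has size $v_{j-1}$. The kernel of this map meets $\Sigma_j$ in a body of size at least $s$. So $|\Sigma_j|\ge v_{j-1}+s$, and
\[
|\Gamma_j|\ge s-(v_j-v_{j-1}).
\]
By our choice of $M$, the $v_j$ are integers. They are nondecreasing and lie in $[0,d]$, so $v_j=v_{j-1}$ for some $j\le n$. The bodies $\Gamma_j$ increase with $j$. Hence, with probability $1-o(1)$,
\begin{equation}\label{gamma}
|\Gamma_n|\ge s,\qquad \sum_{j\le J}|\Gamma_j|\ge Js-d .
\end{equation}

\emph{Step 3: entropy.} We claim that $j\theta\ge\lim\E|\Gamma_j|$ for each $j$. With (\ref{gamma}), this gives $n\theta\ge s$ and $\frac12J(J+1)\theta\ge Js-d$, which is the lemma.

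In case (i), let $\Lambda$ be a body depending on $D$ and containing the $\delta$-ball. Let $\ell/\Lambda$ be the cell containing $\ell$ in a tiling by translates of a box comparable to $\Lambda$, and put
\[
\operatorname{def}(\Lambda)=\lim\E|\Lambda|-\h(\ell\,|\,\ell/\Lambda,D)\ge0 .
\]
The pair $(\ell/\Lambda,\ell/\Lambda')$ determines $\ell/(\Lambda\cap\Lambda')$, and each of its entries determines $\ell/(\Lambda+\Lambda')$. By submodularity of entropy,
\[
\operatorname{def}(\Lambda+\Lambda')+\operatorname{def}(\Lambda\cap\Lambda')\le\operatorname{def}(\Lambda)+\operatorname{def}(\Lambda').
\]
Since $\operatorname{def}(\Lambda_l)=\theta$, we get $\operatorname{def}(\Sigma_j)\le j\theta$. On the other hand, $Y$ and $D$ determine $\ell$, so $\h(\ell|\ell/\Sigma_j,D)\le\lim\E v_j$. Thus $\operatorname{def}(\Sigma_j)\ge\lim\E|\Gamma_j|$.

In case (ii), every $x\in\Gamma_j$ equals $-\sum_{l\le j}t_ly_l+O(\delta)$, where $y_l\in U_l^\perp$, $|y_l|\le1$ and $\sum y_l=O(\delta)$. So
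\[
x\cdot Y=-\sum_{l\le j}y_l\cdot(X+t_lY)+O(\delta).
\]
The variables $(X+t_lY)/U_l$, for $l\le j$, therefore confine $Y$ to a translate of $O(\delta)$ times the polar body of $\Gamma_j$. This set has size $d-|\Gamma_j|$. Their joint entropy given $D$ is at most $j\theta$, while $\h(Y|D)=d$. The claim follows.
\end{proof}

\subsection{Proof of Proposition \ref{mult}}

Take an extremal configuration. By conditioning on events and passing to a diagonal limit, we may assume that $\ii(t_b|C)$ converges in probability to a constant $f(b)$ for each $b$. The function $f$ is $1$-Lipschitz, $f(0)=0$, and $f(b)\ge\beta b$.

Fix $0<\beta'<\beta$ and $0<\eta<(\beta-\beta')/4$. Let $a$ minimize $f(b)-\beta'b$ on $[\eta,\frac12]$. This function is at most $\eta$ at $b=\eta$ and exceeds $\eta$ on $[\frac14,\frac12]$. So $a<\frac14$, and
\begin{equation}\label{frost}
f(a+b)-f(a)\ge\beta'b\qquad(0\le b\le\eta).
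\end{equation}

Let $t'$ be a conditionally independent copy of $t$ given $(C,\ell,t_a)$, and put $Z'=X+t'Y$. Then $(C,\ell,t')$ is extremal, and $\I(t';\ell,t|C,t_a)=0$. Replace $N$ by $\lfloor\eta N\rfloor$, and define
\[
C'=(C,t,Z_a),\quad y=Y,\quad z=\text{the fractional part of }2^{\lfloor aN\rfloor}Z,\quad u=2^{\lfloor aN\rfloor}(t'-t),
\]
where $N$ in these formulas is the original one.

This is a triple with exponent $\beta'$. Indeed, $u$ is $\beta'$-Frostman over $C'$ by (\ref{frost}) and (E1), and it has zero mutual information with $(y,z)$ given $C'$. Since $\eta\le a$, (\ref{ext}) shows that, in the new normalization,
\[
\I(y;z|C')=0,\qquad\h(y|C')=m,\qquad\h(z|C')=d-m .
\]
The vector $z+uy$ is a translate of $2^{\lfloor aN\rfloor}Z'$ by a function of $C'$, and $C'$ determines $Z'_a$. Conditioning on the finer digits of $t'$ changes nothing. So (\ref{ext}), applied to $t'$, gives $\h(z+uy|u,C')\le d-m$.

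Conditioning on an event preserves extremality. Apply Lemma \ref{subspaces}(i) to subintervals of $[0,\eta]$, and (ii) to subintervals of $[a,a+\eta]$. This gives the hypotheses of Theorem \ref{sumproduct} with
\[
\kappa_i=i-\theta_i,\qquad\sigma_i=d-m-\theta_{d-i}.
\]
By that theorem and (\ref{theta}),
\[
m\le e_n(\beta)+\big(d-m-\beta'd+e_n(\beta)\big).
\]
Letting $\beta'\to\beta$ completes the proof. \qed

\section{Proof of Theorem \ref{sumproduct}}\label{sec:sp}

A nonempty finite set $P$ is a \emph{$(\delta,s,\lambda)$-set} if every ball of radius $\rho\in[\delta,1]$ contains at most $\lambda\rho^s|P|$ of its points. We write $|\cdot|_\delta$ for the $\delta$-covering number.

\begin{thm}[The $ABC$ theorem, Orponen--Shmerkin \cite{OS}]\label{ABC}
Let $0<\kappa\le\alpha<1$ and $\alpha-\kappa<\beta\le1$. There is $\chi>0$ such that the following holds for all small dyadic $\delta$. Let $A,B,T\subseteq\delta\mathbb Z\cap[0,1]$. Suppose that $|A|\le\delta^{-\alpha}$, that $B$ is a $(\delta,\kappa,\delta^{-\chi})$-set, and that $T$ is a $(\delta,\beta,\delta^{-\chi})$-set. Then there is $c\in T$ such that
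\[
|\{a+cb:(a,b)\in G\}|_\delta\ge\delta^{-\chi}|A|\quad\text{whenever } G\subseteq A\times B,\ |G|\ge\delta^\chi|A||B|.
\]
\end{thm}

By translating, rescaling and changing signs, we may apply this with $A,B$ in any fixed interval and $T\subseteq[-1,1]$.

\subsection{Uniform triples}

Call a triple in $\R^r$ \emph{uniform with exponents $(\kappa,\sigma)$} if $\ii(y_b|C)\to\kappa b$ and $\ii(z_b|C)\to\sigma b$ in probability for every $b$.

\begin{lem}\label{three}
Such a triple has the following properties.
\begin{enumerate}
\item[(a)] If $\kappa>0$, there is a random line $S$ through $0$ with $p(S)\ge\beta$.
\item[(b)] If $\sigma<r$, there are random hyperplanes $\Pi$ through $0$ with $\sup k(\Pi)\ge\kappa-(1-\beta)$.
\item[(c)] If $r=1$, $\kappa>0$ and $\sigma<1$, then $\sigma\ge\kappa+\beta$.
\end{enumerate}
\end{lem}

\begin{proof}
Round $y,z,u$ to the $\delta$-grid, and let $w=(z+uy)_1$. By (\ref{triple}), $\h(w|y,u,C)=\h(z|C)\ge\h(w|u,C)$. Hence $\I(w;y|u,C)=0$, and $\ii(w|u,C)\to\sigma$ in probability by (E1).

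(a) Let $(y',z')$ be a conditionally independent copy of $(y,z)$ given $(C,u,w)$. Then
\[
\I(y';y,z,u|C)=\I(y';u,w|C)=0,\qquad z'=z+u(y-y')+O(\delta).
\]
For each $b>0$ we have $\ii(y'_b|y,C)\to\kappa b>0$. So $|y-y'|\ge\delta^{o(1)}$ with probability $1-o(1)$. Let $S=\R(y-y')$, choosing any line if $y=y'$. The variables $z,y,y'$ determine $S$ and $z'/S$, and together with $z'$ they determine $u$. Thus
\[
\h(z'|z'/S,S,C)\ge\h(z'|z,y,y',C)\ge\h(u|C)\ge\beta .
\]
This proves (a), because $(C,z')$ has the law of $(C,z)$.

For (b) and (c) we pass to sets. Fix a small $\eps>0$ with $1/\eps$ an integer. For values of $C$ of total probability $1-o(1)$, there is an event $\mathcal G$ of conditional probability $1-o(1)$ on which the following hold. Here all probabilities are conditional on $C$, and $b\in\eps\mathbb Z\cap[0,1]$:
\begin{gather*}
\Prob(y_b)=\delta^{\kappa b\pm\eps},\qquad\Prob(z_b)=\delta^{\sigma b\pm\eps},\qquad\Prob(u_b)\le\delta^{\beta b-\eps},\\
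\Prob(y,z|u)\le\delta^{-\eps}\Prob(y)\Prob(z),\qquad\Prob(w|u)\ge\delta^{\sigma+\eps}.
\end{gather*}
Fix such a value of $C$. Let $A$ and $B$ be the sets of values of $z$ and $y$ on $\mathcal G$. Then $A$ is a $(\delta,\sigma,\delta^{-O(\eps)})$-set of size $\delta^{-\sigma+O(\eps)}$, and the same holds for $B$ with $\kappa$ in place of $\sigma$.

Let $B'\subseteq B$ satisfy $\Prob(y\in B')\ge2\eps$, and let $\mathcal G'=\mathcal G\cap\{y\in B'\}$. The values $c$ with $\Prob(\mathcal G'|u=c)\ge\eps/2$ have total probability at least $\eps/2$. Dyadic pigeonholing of their probabilities gives a $(\delta,\beta,\delta^{-O(\eps)})$-set $T$ of such values. For $c\in T$, let $G_c\subseteq A\times B'$ be the set of values of $(z,y)$ on $\mathcal G'\cap\{u=c\}$. Then
\begin{equation}\label{graph}
|G_c|\ge\delta^{O(\eps)}|A||B|,\qquad|\{a+cb:(a,b)\in G_c\}|_\delta\le\delta^{-O(\eps)}|A| .
\end{equation}

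(c) Suppose $\sigma<\kappa+\beta$, and choose $\sigma<\alpha<\min(1,\kappa+\beta)$. For small $\eps$, (\ref{graph}) contradicts Theorem \ref{ABC} with $\min(\kappa,\alpha)$ in place of $\kappa$.

(b) Fix $\eps'>0$ and take $\eps$ much smaller. Write $\widehat A(\xi)=\sum_{a\in A}e^{-2\pi i\xi\cdot a}$. By (\ref{graph}) and Cauchy--Schwarz, for each $c\in T$ there are at least $\delta^{O(\eps)}|A||B|^2$ solutions of $a-a'+c(b-b')=O(\delta)$ with $a,a'\in A$ and $b,b'\in B'$. Majorizing by a Fej\'er kernel gives
\[
\delta^r\int_{|\xi|\le1/\delta}|\widehat A(\xi)|^2\,\frac1{|T|}\sum_{c\in T}|\widehat{B'}(c\xi)|^2\,d\xi\ge\delta^{O(\eps)}|A||B|^2 .
\]
For $1\le R\le1/\delta$, taking the maximum over cubes $Q$ of side $1/R$, we have
\[
\delta^r\int_{|\xi|\le R}|\widehat A|^2\lesssim(\delta R)^r|A|\max_Q|A\cap Q|\le\delta^{-O(\eps)}(\delta R)^{r-\sigma}|A| .
\]
Since $\sigma<r$, the frequencies $|\xi|\le\delta^{\eps'-1}$ are negligible. So there is $\xi$ with $\delta^{\eps'-1}\le|\xi|\le\delta^{-1}$ and
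\[
\sum_{c\in T}|\widehat{B'}(c\xi)|^2\ge\delta^{O(\eps)}|T||B|^2\ge\delta^{-\beta+O(\eps)}|B|^2 .
\]
As a function of $c$, the sum $\widehat{B'}(c\xi)$ has frequencies $O(1/\delta)$, and $T$ is $\delta$-separated. The large sieve inequality therefore bounds the left side by
\[
O(\delta^{-1})\,|B|\max_j\#\{b\in B':j\le\xi\cdot b<j+1\}.
\]
It follows that some slab of width $\delta$ contains at least $\delta^{1-\beta+O(\eps')}|B|$ points of $B'$.

Remove these points and repeat, starting from $B'=B$. All of $B$, except for a part of probability $2\eps$, is partitioned into pieces of at least this size, each lying in a slab of width $\delta$. Let $\Pi$ be parallel to the slab of the piece containing $y$, and arbitrary if there is no such piece. The piece determines $\Pi$ and $y/\Pi$, and each of its points has probability $\delta^{\kappa\pm\eps}$. Hence $k(\Pi)\ge\kappa-(1-\beta)-O(\eps')$.
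\end{proof}

\subsection{Marked subspaces}

Triples are preserved by the operations we need. Reveal $z+uy$ in stages, either by scales or by quotients modulo nested subspaces that are functions of $C$. At each stage, condition also on the earlier stages of $y$ and $z$. This can only lower the total entropy. By the first condition in (\ref{triple}), each stage still has at least the entropy of the corresponding stage of $z$. By the second condition, equality must then hold at every stage. So windows and subquotients of triples are triples.

The same argument, with (E2), applies to conditioning on an event. We may also adjoin to the base any $V$ with $\I(V;y,z,u|C)=0$. From now on, classes of triples are required to be closed under this last operation too. The triples satisfying the hypotheses of Theorem \ref{sumproduct} form such a class. For this we take, at each term, the worst subspace and the worst event of probability at least $1/j$, for $j=1,2,\dots$.

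A \emph{mark} is a subspace of fixed dimension that is a function of the base. For a mark $U$, put
\[
\phi(U)=k(U)-(1-\beta)\dim U,\qquad\psi(U)=p(U)-\beta\dim U .
\]
The functionals $k(U)$ and $p(U)$ are subadditive by the chain rule, and hence so are $\phi$, $\psi$ and $\phi+\psi$.

To \emph{choose a mark maximizing} one of these means the following. Maximize over all members of the current class and all marks satisfying the stated inclusions, and fix a dimension for which the maximum is attained. Among the maximizers, maximize $k$ and then $p$ of the new mark. The result is a new class, on which $k$ and $p$ of every mark chosen so far are constant.

\begin{lem}\label{marked}
Consider a class with marks $F'\subsetneq F$, such that $k$ and $p$ of both marks are constant. Put
\[
r=\dim F-\dim F',\qquad\kappa=k(F)-k(F'),\qquad\sigma=p(F)-p(F').
\]
\begin{enumerate}
\item[(a)] If $\kappa>0$, some member has a mark $F'\subset S\subseteq F$ with $\dim S=\dim F'+1$ and $\psi(S)\ge\psi(F')$.
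\item[(b)] If $\sigma<r$, some member has a mark $F'\subseteq\Pi\subset F$ with $\dim\Pi=\dim F-1$ and $\phi(\Pi)\ge\phi(F)$.
\item[(c)] If $r=1$, $\kappa>0$ and $\sigma<1$, then $\sigma\ge\kappa+\beta$.
\end{enumerate}
\end{lem}

\begin{proof}
Take any member. Let $\bar y,\bar z$ be the projections of $y,z$ to $F\cap F'^\perp\cong\R^r$, and let $\bar C=(C,(y/F)_1,(z/F)_1)$. Then $(\bar C;\bar y,\bar z,u)$ is a triple. We check that it is uniform with exponents $(\kappa,\sigma)$.

The window $[0,b]$ belongs to the class, so $\h(\bar y_b|\bar C)\le\h(\bar y_b|(y/F)_b,C)=\kappa b$. Using also the window $[b,1]$, we get
\[
k(F)\le\h(\bar y_b|\bar C)+b\,k(F')+(1-b)k(F).
\]
So $\h(\bar y_b|\bar C)=\kappa b$. This remains true after conditioning on any event, and so $\ii(\bar y_b|\bar C)\to\kappa b$ in probability by (E2). The same argument applies to $\bar z$. Now (c) is Lemma \ref{three}(c).

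For (b), take a hyperplane $\bar\Pi$ from Lemma \ref{three}(b), conditionally independent of the other variables given $(\bar C,\bar y_1)$. Let $\Pi=F'+\bar\Pi$. By the chain rule,
\[
k(\Pi)\ge k(F')+\h(\bar y|\bar y/\bar\Pi,\bar\Pi,\bar C),
\]
and the supremum of the right side is at least $k(F)-(1-\beta)$.

It remains to turn $\Pi$ into a mark. Only its joint law with $(C,y_1)$ matters for $k(\Pi)$, so we may recouple it to be conditionally independent of $(z,u)$ given these. Zoom with $\omega=\Pi$, rounding among the subspaces between $F'$ and $F$. By the chain rule, $k(\Pi)$ is at most its average over the windows. After zooming, the rounded $\Pi$ has zero mutual information with $(y,z,u)$ given the base, so it can be adjoined to the base. The supremum is attained by a diagonal limit.

Part (a) follows in the same way from Lemma \ref{three}(a), with $z$ in place of $y$.
\end{proof}

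We record two consequences, for marks $F'\subseteq F$ on which $k$ and $p$ are constant.
\begin{enumerate}
\item[(A)] Choose a mark $W$ between $F'$ and $F$ maximizing $\psi$, with the largest possible dimension. Then $k(W)=k(F)$.
\item[(B)] Choose a mark $U$ between $F'$ and $F$ maximizing $\phi$, with the smallest possible dimension. Then $p(U)-p(F')=\dim U-\dim F'$.
\end{enumerate}
Indeed, if (A) failed, Lemma \ref{marked}(a) for the pair $W\subset F$ would give a larger maximizer. If (B) failed, Lemma \ref{marked}(b) for the pair $F'\subset U$ would give a smaller one.

\subsection{Splitting}

Call a pair of marks $F'\subseteq F$ \emph{balanced} in a class if $k$ and $p$ of both are constant, and if
\begin{equation}\label{balanced}
\phi(U)\le\phi(F'),\qquad\psi(U)\le\psi(F)
\end{equation}
for every member and every mark $U$ with $F'\subseteq U\subseteq F$.

\begin{prop}\label{split}
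A balanced pair satisfies $\sigma\ge\kappa+\beta r$, in the notation of Lemma \ref{marked}.
\end{prop}

\begin{proof}
We induct on $r$, the case $r=0$ being trivial. Taking $U=F$ and $U=F'$ in (\ref{balanced}) gives $\kappa\le(1-\beta)r$ and $\sigma\ge\beta r$. So we are done if $\kappa=0$ or $\sigma=r$. Assume that $\kappa>0$ and $\sigma<r$. If $r=1$, apply Lemma \ref{marked}(c).

Let $r\ge2$ and write $\Psi=\phi+\psi$. Choose a mark $U$ with $F'\subsetneq U\subsetneq F$ maximizing $\Psi$. The marks $S$ and $\Pi$ of Lemma \ref{marked} were candidates for $U$. Since $k(S)\ge k(F')$ and $p(\Pi)\ge p(F)-1$, they satisfy
\[
\Psi(S)\ge\Psi(F')-(1-\beta),\qquad\Psi(\Pi)\ge\Psi(F)-(1-\beta).
\]
It follows that
\begin{equation}\label{key}
\Psi(U')\le\Psi(U)+1-\beta
\end{equation}
for every mark $U'$ with $F'\subseteq U'\subseteq F$, including $F'$ and $F$ themselves.

We claim that both $F'\subset U$ and $U\subset F$ are balanced in the new class. For each pair, one condition in (\ref{balanced}) is inherited. It remains to show that $\phi$ does not exceed $\phi(U)$ between $U$ and $F$, and that $\psi$ does not exceed $\psi(U)$ between $F'$ and $U$.

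Suppose that the first statement fails. Then (B), applied to $U\subset F$, gives $U'\supsetneq U$ with $\phi(U')>\phi(U)$ and $p(U')-p(U)=\dim U'-\dim U$. So $\psi(U')\ge\psi(U)+1-\beta$, contradicting (\ref{key}).

Suppose that the second statement fails. Then (A), applied to $F'\subset U$, gives $W\subsetneq U$ with $\psi(W)>\psi(U)$ and $k(W)=k(U)$. So $\phi(W)\ge\phi(U)+1-\beta$, again contradicting (\ref{key}).

The claim is proved. Apply the induction hypothesis to the two pairs and add the results.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sumproduct}]
In the class of triples satisfying the hypotheses, maximize $k(\R^d)=\h(y|C)$ and then $p(\R^d)$. It suffices to bound the resulting constant $k(\R^d)$.

Choose $U$ by (B) for the pair $0\subset\R^d$. Then choose $W$ by (A) for the pair $U\subseteq\R^d$. We have $p(U)=\dim U$ and $k(W)=k(\R^d)$, and the pair $U\subseteq W$ is balanced. By Proposition \ref{split},
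\[
\psi(W)\ge\psi(U)+k(W)-k(U)=(1-\beta)\dim U+k(\R^d)-k(U).
\]
That is, $k(\R^d)\le\phi(U)+\psi(W)$, which is the desired inequality.
\end{proof}

\section{A sticky example attaining the exponent}\label{sec:example}

The examples of Wolff \cite{Wolff} and Zhang \cite{Zhang} are built at a single scale. We repeat such a construction in many digits to make it sticky.

\begin{prop}
For every $0<\beta<1$ and $\eta>0$, there are arbitrarily small $\delta$ and sets $L,E$ satisfying (a), (b), (c) of Theorem \ref{discrete}, such that $E$ has at most $\delta^{-\gamma_n(\beta)-\eta}$ cubes.
\end{prop}

\begin{proof}
Let $q$ be large. Put $M=2^q$, $R=\lfloor M^\beta\rfloor$, $\tau=M^{-2}$ and $\delta=\tau^q$. Factors $M^{O(1)}$ and $O(q)^q$ are both $\delta^{-o(1)}$, so it suffices to check (a), (b), (c) at the scales $\tau^j$. Let $\mathcal P_M$ be the set of numbers $\sum_{j<q}c_j\tau^j$ with integer digits $c_j\in[M/2,M]$, and define $\mathcal P_R$ in the same way.

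For $g,g'\in\mathcal P_M$, put
\[
X=-\frac g{4M},\qquad Y=\frac{g+\sqrt2\,g'}{4M}.
\]
Let $L$ be the $d$-fold product of this set of pairs. The first $j$ digits determine $(X,Y)$ up to $O(\tau^j)$, which gives (a). The numbers $(c+\sqrt2c')/M$ formed from single digits are $\gtrsim\tau$ apart. So an interval of length $\tau^j$ is compatible with $O(1)^j$ choices of the first $j$ digits of $(g,g')$, which gives (b).

On every line use the times $t=a/(a+\sqrt2a')$. Here $(a,a')$ is uniform among the pairs in $\mathcal P_R^2$ whose leading digits are coprime, which form a positive proportion of all pairs. If $(a,a')$ and $(b,b')$ give times within $\tau^j$ of each other, then $|ab'-a'b|\lesssim R^2\tau^j$. As a polynomial in $\tau$, the expression $ab'-a'b$ has integer coefficients of size $O(qR^2)=o(1/\tau)$. So its first $j$ coefficients vanish. Given $(a,a')$, coprimality then leaves $O(1)$ choices for each successive pair of digits of $(b,b')$. An interval of length $\tau^j$ thus has mass at most $O(1)^jR^{-2j}$, which gives (c).

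Finally, in each coordinate,
\[
X+tY=\frac{\sqrt2\,(ag'-a'g)}{4M(a+\sqrt2a')}.
\]
The polynomial $ag'-a'g$ has integer coefficients of size $O(qRM)$. Discarding the powers $\tau^j$ with $j\ge q$ changes the displayed quantity by $O(q\delta)$. For fixed $(a,a')$, its values are therefore covered by $O(qRM)^q=\delta^{-(1+\beta)/2-o(1)}$ intervals of length $\delta$. There are at most $R^{2q}\le\delta^{-\beta}$ times. So the marked points lie in at most $\delta^{-\beta-d(1+\beta)/2-o(1)}=\delta^{-\gamma_n(\beta)-o(1)}$ cubes.
\end{proof}

\begin{rem}
Theorem \ref{sumproduct} holds for every $0<\beta<1$. The sticky case of Conjecture \ref{conj} in this whole range would therefore follow from Lemma \ref{subspaces} with $\theta_i=\beta i$. We have not been able to prove that version of the lemma.
\end{rem}

\end{document}
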